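\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\Hy}{\mathbb{H}^3}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}

\begin{document}

\title{Stability of the expanding vacuum bubble\\ in three space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}\ \ We prove nonlinear asymptotic stability for Coleman's bubble,
the Lorentz invariant solution of a scalar field equation in $\R^{1+3}$ which describes
the decay of a false vacuum. The perturbations are small and decay at infinity. They need
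not be symmetric or compactly supported, and no thin-wall assumption is made. The theorem
covers every quartic potential with a false vacuum. The perturbed solution converges
uniformly, at a polynomial rate, to a bubble whose wall is delayed by an amount $f(\omega)$
in the direction $\omega\in\Sp$. We also show that this function of the angle is
necessary: arbitrarily small perturbations can fail to converge to any Poincar\'e image of
the bubble. The proof combines weighted energy estimates in the exterior region with a
foliation of the interior region by deformed hyperboloids.

\section{Introduction}\label{s1}

We consider the scalar field equation
\begin{equation}\label{eq}
-\Box\phi+V'(\phi)=0,\qquad \Box=-\p_t^2+\Delta,
\end{equation}
in $\R^{1+3}$. The smooth potential $V$ has a local minimum at $0$, the false vacuum, and a
lower one at $\phi_+>0$, the true vacuum. The basic example is
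\begin{equation}\label{quartic}
V(\phi)=\tfrac12m^2\phi^2-\tfrac13g_3\phi^3+\tfrac14g_4\phi^4,
\qquad m,g_3,g_4>0,\quad \inf V<0.
\end{equation}
In general we assume the following.
\begin{itemize}
\item[(H1)] $V(0)=V'(0)=0$ and $m^2:=V''(0)>0$. The equation $\Delta\Phi=V'(\Phi)$ in $\R^4$
has a smooth radial solution $\Phi(\rho)$, called the bounce, with $\Phi'<0$ for $\rho>0$ and
$\Phi(\infty)=0$.
\item[(H2)] On radial functions in $L^2(\R^4)$, the operator $-\Delta+V''(\Phi)$ has at most
one eigenvalue in $(-\infty,0]$, counted with multiplicity.
\item[(H3)] There are $\Phi(0)<\phi_+<\phi^*$ such that $V'<0$ on $[\Phi(0),\phi_+)$, $V'>0$ on
$(\phi_+,\phi^*]$, $V(\phi^*)\ge V(\Phi(0))$ and $\mu^2:=V''(\phi_+)>0$.
\end{itemize}
These hold for every potential \eqref{quartic}; see Appendix \ref{sA}. The bounce gives the
Lorentz invariant solution
\[
\phi_b(t,x)=B(t^2-|x|^2),\qquad 4\sigma B''+8B'+V'(B)=0,\qquad B(-\rho^2)=\Phi(\rho).
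\]
This is the vacuum bubble. It is close to $0$ far outside the light cone and close to $\phi_+$
deep inside it. Its wall accelerates to the speed of light and has width of order $1/t$. We
prescribe the initial data
\begin{equation}\label{data}
(\phi,\p_t\phi)|_{t=0}=(\Phi(|x|)+\phi_0,\ \phi_1).
\end{equation}

The bubble was introduced by Coleman \cite{C} as the classical evolution which follows the
tunnelling of a false vacuum. The bounce was constructed in \cite{CGM,BL}, and (H2) is the
usual requirement of a single negative mode \cite{CC}, together with non-degeneracy.
Non-spherical bubbles were studied in the physics literature by Adams, Freese and Widrow
\cite{AFW} and by Garriga and Vilenkin \cite{GV}. At the linear level, and for thin walls,
distortions of the wall freeze instead of decaying. In the thin-wall limit the wall is a
timelike hypersurface of constant mean curvature, which Galv\~ao-Sousa and Jerrard \cite{GJ}
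justified on bounded time intervals. The closest earlier work is by Wong \cite{W}. For that
geometric equation he proved future stability of the expanding solution, in a sense adapted to
its horizons, and showed that modulation by symmetries does not suffice. For the field
equation itself, asymptotic stability is known for several non-accelerating solitons, such as
the planar $\phi^4$ kink in three dimensions \cite{Cu} and kinks on the line \cite{CL,CLY}.
Global existence for \eqref{quartic} is classical. However, we know of no rigorous description
of the long-time behaviour of solutions near $\phi_b$, even in spherical symmetry. We give one
here.

Below, $A\lesssim A'$ means $A\le CA'$ with $C$ depending only on $V$ and $\Phi$, and
$A\sim A'$ means $A\lesssim A'\lesssim A$. We write $\langle x\rangle=(1+|x|^2)^{1/2}$ and
$x=r\omega$ with $r=|x|$, $\omega\in\Sp$.

\bigskip
\noindent{\bf Major difficulties and key ideas.} The background is large and does not decay
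along the light cone. Moving the wall by $\eps$ changes the field by an amount of order one
after time $1/\eps$, and the displacement depends on $\omega$. Thus the linearized equation has
infinitely many growing modes, and each Lorentz vector field applied to the perturbation costs
a power of $t$.

We start from the method used by Zhang \cite{Z}, following Huneau and Stingo \cite{HS}, for
wave-Klein-Gordon systems with non-compactly supported data. Outside the cone, the weight
$(2+r-t)^{1+\lambda}$ in the energy produces a positive space-time integral of the mass term.
Inside the cone one works on hyperboloids, as in \cite{K,LM}. We adapt both halves to the bubble.

In the exterior region we treat one direction $\omega$ at a time, and follow the wall by
boosting in that direction. The equation becomes autonomous and $\phi_b$ becomes an
equilibrium. We use a boosted form of the exterior weight. The mass integral which it produces
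for one derivative more absorbs the growth of the weighted energy at the previous order. At the
top order the boost itself gives damping, as in the red-shift estimates of \cite{DR,Wa}. Hence
the linearized flow is a contraction up to a compact operator. As in the study of self-similar
blow-up \cite{D}, it remains to classify modes. Only three of them fail to decay, and all three
are translations. We remove them by recentring the bubble at discrete times. The infinitely
many growing modes are thus replaced by three parameters for each $\omega$, and no derivatives
are lost.

In the interior region the standard hyperboloids cross the displaced wall and cannot be used.
We replace them by the surfaces parallel to a level set of $\phi$. The perturbation is not
known to have finite energy on these surfaces. We therefore prove a local energy bound with
polynomial growth, and remove the growth by integrating along the normal lines.

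\bigskip
Our main results are the following.

\begin{thm}\label{thm1}
Assume {\rm(H1)--(H3)}. There are $N\in\mathbb N$, $\gamma\in(0,1/5]$ and $\eps_0>0$ with the
following property. Let $\phi_0,\phi_1$ be Schwartz functions with
\[
\|\langle x\rangle^N\phi_0\|_{H^{N+1}(\R^3)}+\|\langle x\rangle^N\phi_1\|_{H^{N}(\R^3)}
\le\eps\le\eps_0 .
\]
Then the solution of \eqref{eq}, \eqref{data} exists for all $t\ge0$. There is a function $f$
with $\|f\|_{C^{1,\gamma}(\Sp)}\lesssim\eps$ such that, with
\[
\sigma_f:=(t-r-f(\omega))(t+r)-|\nabla f(\omega)|^2,
\]
we have, for all $t,r\ge0$ and $\omega\in\Sp$,
\begin{equation}\label{main}
|\phi(t,r\omega)-B(\sigma_f)|\lesssim\eps(1+t+r)^{-\gamma}.
\end{equation}
Moreover $|\phi-\phi_+|\lesssim\sigma_f^{-3/4}$ wherever $\sigma_f\ge1$.
\end{thm}

The Poincar\'e images of $\phi_b$ are its translates, and they correspond to functions
$f(\omega)=c^0-\vec c\cdot\omega$. Other functions occur as well.

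\begin{thm}\label{thm2}
Assume {\rm(H1)--(H3)}, and let $g$ be a finite sum of spherical harmonics. There are
$\phi_0,\phi_1\in C_c^\infty(\R^3)$ such that the function $f_\eps$ associated with the
perturbation $(\eps\phi_0,\eps\phi_1)$ satisfies $f_\eps/\eps\to g$ uniformly as $\eps\to0$. If
$g$ has a component of degree at least $2$, then for all small $\eps>0$ and all $c\in\R^{1+3}$,
\[
\liminf_{t\to\infty}\ \sup_x|\phi(t,x)-\phi_b((t,x)-c)|\ge\min\{\Phi(0),\phi_+-\Phi(0)\}.
\]
\end{thm}

Section \ref{s2} contains the notation, the function spaces and the energy estimate. Section
\ref{s3} treats the exterior region and constructs $f$. Section \ref{s4} treats the interior
region and completes the proof of Theorem \ref{thm1}. Theorem \ref{thm2} is proved in Section
\ref{s5}.

\section{Preliminaries}\label{s2}

\subsection{Notations}

The following facts are proved in Appendix \ref{sA}.

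\begin{lem}\label{bubble}
The function $B$ is smooth on $\R$, and the following hold.
\begin{itemize}
\item[i)] There is $c>0$ such that $|B^{(k)}(\sigma)|\le C_ke^{-c|\sigma|^{1/2}}$ for
$\sigma\le2$ and all $k$.
\item[ii)] There is $\sigma_*\in(0,1/4]$ such that $B'>0$ on $(-\infty,\sigma_*]$.
\item[iii)] The function $\Theta(s):=B(s^2)$ takes values in $[\Phi(0),\phi^*]$, and
$|\Theta-\phi_+|+|\Theta'|\lesssim(1+s)^{-3/2}$ for $s\ge0$.
\end{itemize}
\end{lem}

We multiply $V$ by a cut-off equal to $1$ on $[-1,\phi^*+1]$. This is harmless, since
\eqref{main} will show that $\phi$ stays in that interval. Standard energy estimates now give a
global smooth solution, which is Schwartz in $x$, locally uniformly in $t$. For each fixed
$T_0$ and small $\eps$ they also give
\begin{equation}\label{cauchy}
|\p^k(\phi-\phi_b)|\le C_{T_0}\,\eps\langle x\rangle^{-N},\qquad |t|\le T_0,\quad k\le N-2,
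\end{equation}
where $\p^k$ is any derivative of order $k$. Fix a smooth function $\chi_0(t)$ equal to $0$ for
$t\le-1$ and to $1$ for $t\ge0$, and put
\[
\tilde\phi:=\phi_b+\chi_0(t)(\phi-\phi_b),\qquad F:=-\Box\tilde\phi+V'(\tilde\phi).
\]
Then $\tilde\phi=\phi$ for $t\ge0$, and $F$ is supported in $\{-1\le t\le0\}$.

Given $\omega\in\Sp$, we use the coordinates
\[
u=t-\omega\cdot x,\qquad v=t+\omega\cdot x,\qquad
y=x-(\omega\cdot x)\omega\in\omega^\perp\simeq\R^2,
\]
in which $-\Box=4\p_u\p_v-\Delta_y$. For $a\in\R$ and $b\in\omega^\perp$ with $|a|,|b|\le1$, define
\begin{equation}\label{frame}
\psi^{a,b}(\tau,w,y):=\tilde\phi\big|_{(u,v,y)\to(a+e^{-\tau}w,\ e^\tau,\ b+y)}-B(\sigma),
\qquad\sigma:=w-|y|^2 .
\end{equation}
A translation in $\tau$ is a boost. Let $F^{a,b}$ be $F$ in the same variables. Then
$\psi=\psi^{a,b}$ solves
\begin{equation}\label{psieq}
(\cP+W)\psi=F^{a,b}-\cN(\psi),\qquad \cP:=4(\p_\tau+w\p_w+1)\p_w-\Delta_y,
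\end{equation}
where $W:=V''(B(\sigma))$ and $\cN(\psi):=V'(B+\psi)-V'(B)-W\psi$. On $\{w\le2\}$ the function
$\psi^{a,b}$ is smooth and decays rapidly in $(w,y)$ with all its derivatives, locally uniformly
in $\tau$. Indeed, $t$ is bounded above there, and $\tilde\phi=\phi_b$ for $t\le-1$.

We commute with the vector fields
\[
Y_0=\p_w,\qquad Y_j=\p_{y_j}+2y_j\p_w\quad(j=1,2),\qquad Y^I=Y_0^{i_0}Y_1^{i_1}Y_2^{i_2}.
\]
They are the coordinate vector fields of $(\sigma,y)$. The fields $e^\tau Y_0$ and $e^\tau Y_j$
are a null translation and two null rotations, so they commute with $\Box$. Hence
\begin{equation}\label{comm}
Y^I\cP=(\cP+4|I|\p_w)Y^I .
\end{equation}

For $\ell\in[\frac12,2]$ let $\Omega_\ell:=\{(w,y):w\le\ell\}$. Our weight is $\kappa:=3-w$, which
satisfies $1\le\kappa\le3-\sigma$ on $\Omega_2$. Put $U:=W-m^2$. We fix $\lambda=40$, a constant
$\Lambda\ge1$ and an integer $M$ such that
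\begin{equation}\label{const}
\tfrac12m^2\Lambda\ge2\lambda+1,\qquad M\ge\lambda+1,\qquad M\ge2\|\kappa U\|_{L^\infty(\Omega_2)} .
\end{equation}
Define
\begin{gather*}
E_I(\psi):=\int_{\Omega_\ell}\kappa^{\lambda+|I|}|\p_wY^I\psi|^2\dd w\dd y,\qquad
\|\psi\|_{X_\ell}^2:=\sum_{|I|\le M}\Lambda^{|I|}E_I(\psi),\\
\|G\|_{\cG_\ell}^2:=\sum_{|I|\le M}\int_{\Omega_\ell}\kappa^{\lambda+|I|}|Y^IG|^2\dd w\dd y,\qquad
[\psi]^2:=\sum_{|I|\le M-1}\int_{\Omega_\ell}e^{-c|\sigma|^{1/2}}|Y^I\psi|^2\dd w\dd y .
\end{gather*}
The Hilbert space $X_\ell$ is the completion of $C_c^\infty(\R^3)|_{\Omega_\ell}$. It contains all
smooth functions which decay rapidly with their derivatives.

On the support of $F$ we have $e^\tau+|y|\lesssim\langle x\rangle$ and
$|w|\lesssim\langle x\rangle^2$. Each derivative in $(\tau,w,y)$ therefore costs a fixed power of
$\langle x\rangle$. We choose $N$ so large, in terms of $M$, that \eqref{cauchy} gives for $\tau\ge0$
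\begin{equation}\label{force}
\sum_{k\le M}|\p^k_{\tau,w,y}F^{a,b}|\lesssim\eps e^{-\tau}(1+|w|+|y|)^{-\lambda-2M},\qquad
\|F^{a,b}(\tau)\|_{\cG_2}\lesssim\eps e^{-\tau},
\end{equation}
and also $\|\psi^{0,0}(0)\|_{X_1}\lesssim\eps$.

\subsection{Sobolev and Hardy inequalities}

\begin{lem}\label{sob}
Let $\psi\in X_\ell$.
\begin{itemize}
\item[i)] For $|I|\le M$,
$\int_{\Omega_\ell}\kappa^{\lambda+|I|-2}|Y^I\psi|^2\le4(\lambda+|I|-1)^{-2}E_I(\psi)$.
\item[ii)] For $|I|\le M-2$, $|Y^I\psi|\lesssim\kappa^{-(\lambda+|I|-2)/2}\|\psi\|_{X_\ell}$.
\item[iii)] If $\|\psi\|_{X_\ell}\le1$, then $\|\cN(\psi)\|_{\cG_\ell}\lesssim\|\psi\|_{X_\ell}^2$.
\item[iv)] If $|\alpha|,|\beta|\le1$ and $\ell'+|\alpha|\le\ell$, then
$\|\psi(\cdot+\alpha,\cdot+\beta)\|_{X_{\ell'}}\lesssim\|\psi\|_{X_\ell}$.
\item[v)] $[\psi]\lesssim\|\psi\|_{X_\ell}$, and $[\psi_n]\to0$ whenever $\psi_n\to0$ weakly in $X_\ell$.
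\end{itemize}
\end{lem}

\begin{proof}
i) For $q>1$, write $(q-1)\kappa^{q-2}=-\p_w\kappa^{q-1}$ and integrate by parts. The boundary
term has a good sign, so $(q-1)\int\kappa^{q-2}g^2\le2\int\kappa^{q-1}|g\,\p_wg|$. Apply the
Cauchy-Schwarz inequality.

ii) In the coordinates $(\sigma,y)$ the sets $\{w\le w_0\}$ are translates of one solid
paraboloid, which has the uniform cone property. Apply $H^2\subset L^\infty$ on this set, where
$\kappa\ge3-w_0$, and use i).

iii) We have $\cN(\psi)=\psi^2\int_0^1(1-\xi)V'''(B+\xi\psi)\dd\xi$. So $Y^I\cN$ is bounded by a
sum of products of factors $|Y^JB|$ and at least two factors $|Y^{I'}\psi|$, whose orders add up
to $|I|$. Estimate the $\psi$-factor of highest order by i), the other ones by ii), and use
$|Y^JB|\lesssim\kappa^{-|J|/2}$. The total power of $\kappa$ gained is at least
$(2\lambda-4+|I|)/2\ge(\lambda+|I|)/2$.

iv) The translation preserves $Y_0$, changes $Y_j$ into $Y_j-2\beta_jY_0$, and changes $\kappa$ by
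a bounded factor.

v) Use i), Rellich's theorem, and the fact that $\sigma\to-\infty$ at infinity in $\Omega_\ell$.
\end{proof}

\subsection{Energy estimates}

\begin{prop}\label{energy}
Let $\ell(\tau)\in[1,2]$ be Lipschitz with $\ell'\le\ell$. Let $\psi$ be a smooth, rapidly decaying
solution of $(\cP+W)\psi=G$ on $\{w\le\ell(\tau)\}$. Then
\begin{equation}\label{en}
\frac{\rm d}{{\rm d}\tau}\|\psi\|_{X_{\ell(\tau)}}^2+\|\psi\|_{X_{\ell(\tau)}}^2
\le C[\psi]^2+C\|G\|_{\cG_{\ell(\tau)}}^2 .
\end{equation}
If $G=0$, $|I|=M$ and $i_0=0$, then also
\begin{equation}\label{entan}
\frac{\rm d}{{\rm d}\tau}E_I(\psi)+E_I(\psi)\le0 .
\end{equation}
\end{prop}

\begin{proof}
Let $k=|I|$, $\Psi=Y^I\psi$ and $h=\kappa^{\lambda+k}$. By \eqref{comm},
\[
4(\p_\tau+w\p_w+1+k)\Psi_w-\Delta_y\Psi+m^2\Psi=Y^I(G-U\psi).
\]
Multiplying by $h\Psi_w$ and integrating gives
\begin{multline*}
2E_I'+\int\big(4(1+k)h-2(wh)'\big)\Psi_w^2+\frac12\int|h'|\big(|\nabla_y\Psi|^2+m^2\Psi^2\big)\\
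+\int_{w=\ell}h\Big(2(\ell-\ell')\Psi_w^2+\tfrac12|\nabla_y\Psi|^2+\tfrac12m^2\Psi^2\Big)\dd y
=\int h\Psi_w\,Y^I(G-U\psi).
\end{multline*}
The boundary term is non-negative. Since $-w\le\kappa$, we have $(wh)'\le(1+\lambda+k)h$. With
$D_I:=\int\kappa^{\lambda+k-1}\Psi^2$ we obtain
\begin{equation}\label{enI}
2E_I'+2(k+1-\lambda)E_I+\tfrac12m^2D_I\le\int h|\Psi_w|\,|Y^I(G-U\psi)| .
\end{equation}

For $k=M$, Lemma \ref{sob} i) and \eqref{const} give
\[
\int h|\Psi_w||U\Psi|\le\frac{2\|\kappa U\|_{L^\infty}}{\lambda+M-1}E_I\le E_I .
\]
After this term is moved to the left, the coefficient of $E_I$ is at least $3$. If $i_0=0$, then
$Y^I$ commutes with $U$, and \eqref{entan} follows. All other terms containing $U$, for any $k\le M$,
involve at most $M-1$ derivatives of $\psi$. By Lemma \ref{bubble} i) they are bounded by
$CE_I^{1/2}[\psi]$.

For $k<M$ we use the mass term of the next order, through the identity $E_I=D_{I+(1,0,0)}$.
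Multiply \eqref{enI} by $\Lambda^k$ and sum over $I$. The total coefficient of $\Lambda^kE_I$ is
then at least $2(1-\lambda)+\frac12m^2\Lambda\ge3$. Hence
\[
2\frac{\rm d}{{\rm d}\tau}\|\psi\|_{X_\ell}^2+3\|\psi\|_{X_\ell}^2
\le C\|\psi\|_{X_\ell}\big([\psi]+\|G\|_{\cG_\ell}\big),
\]
which implies \eqref{en}.
\end{proof}

\section{Stability in the exterior region}\label{s3}

All constants in this section are independent of $\omega$.

\subsection{The linearized flow}

We first solve $(\cP+W)\psi=0$ with data $\psi_0\in C_c^\infty(\R^3)$ at $\tau=0$, by the method of
\cite{R}. In the original variables this is the equation $4\psi_{uv}=\Delta_y\psi-V''(\phi_b)\psi$,
with data on $\{v=1\}$ supported in $\{|u|,|y|\le R\}$. Integration in $u$ from $-\infty$
determines all the derivatives $\p_v^j\psi$ on $\{v=1\}$. By Borel's lemma there is a smooth
function with this Taylor series, supported in $\{u\ge-R,\ |y|\le R\}$. Its error vanishes to
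infinite order on $\{v=1\}$, so the error remains smooth when cut off to $\{v\ge1\}$. We subtract
the forward solution with this source. The result is a smooth solution for $v\ge1$. By finite
speed of propagation it has bounded support in each set $\{1\le v\le C,\ u\le C\}$.

By Proposition \ref{energy} and Lemma \ref{sob} v), the solution operator extends to a map
$X_1\to X_{\ell(\tau)}$ of norm at most $e^{C\tau}$, for any admissible function $\ell$ with
$\ell(0)=1$. It reproduces every smooth rapidly decaying solution, and the integrated forms of
\eqref{en} and \eqref{entan} persist by density. For $\ell\equiv1$ we obtain a strongly continuous
semigroup $S(\tau)$ on $X_1$. Differentiating $\phi_b$ in $u$ and $y_j$ gives the solutions
$e^\tau B'(\sigma)$ and $y_jB'(\sigma)$.

We call a solution of the form $e^{z\tau}\sum_{j=0}^J\tau^j\chi_j$ a \emph{mode of exponent}
$z\in\mathbb C$.

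\begin{lem}\label{ode}
Consider a non-zero mode of exponent $z$, $\mathrm{Re}\,z\ge0$, whose coefficients
$\chi_j\in C^2((-\infty,1))$ depend only on $\sigma$. Suppose that $\chi_j$ and $\chi_j'$ are bounded as
$\sigma\to-\infty$. Then $z=1$ and the mode is a multiple of $e^\tau B'$.
\end{lem}

\begin{proof}
On functions of $(\tau,\sigma)$ we have $\cP=4(\p_\tau+\sigma\p_\sigma+2)\p_\sigma$. The top
coefficient $\chi=\chi_J\not\equiv0$ therefore solves
\begin{equation}\label{modeeq}
4\sigma\chi''+4(z+2)\chi'+W\chi=0 .
\end{equation}
This gives $\chi'(\sigma)=-\frac14\int_0^1\xi^{z+1}(W\chi)(\xi\sigma)\dd\xi$. So $\chi$ is determined
by $\chi(0)$, and $\chi(0)\ne0$. The function $\eta(\rho):=\rho^z\chi(-\rho^2)$ satisfies
\begin{equation}\label{eta}
-\eta''-\frac3\rho\eta'+V''(\Phi)\eta=-\frac{z(z+2)}{\rho^2}\eta .
\end{equation}
Thus $\rho^{3/2}\eta$ solves $g''=(m^2+q)g$ with $q$ integrable at infinity. This equation has a
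basis of solutions asymptotic to $e^{\pm m\rho}$. As $\chi$ is bounded, $\eta$ and $\eta'$ decay
exponentially. Near $0$ we have $\eta=O(1)$ and $\eta'=O(\rho^{-1})$. Hence $\eta\in H^1(\R^4)$.

Consider the Hermitian forms
\[
\cQ(\eta,\zeta)=\int_0^\infty(\eta'\bar\zeta'+V''(\Phi)\eta\bar\zeta)\rho^3\dd\rho,\qquad
(\eta,\zeta)_*=\int_0^\infty\eta\bar\zeta\,\rho\dd\rho .
\]
By \eqref{eta}, $\cQ(\eta,\zeta)=-z(z+2)(\eta,\zeta)_*$ for radial $\zeta\in H^1(\R^4)$. Taking
$\zeta=\eta$ shows that $z(z+2)$ is real, so $z$ is real and $z\ge0$. The function $\Phi'$ solves
\eqref{eta} with $z=1$. If $z\ne1$, then $\eta$ and $\Phi'$ are orthogonal for both forms, and
$\cQ\le0$ on their two-dimensional span. This contradicts (H2). So $z=1$ and $\chi_J=c_0B'$ with
$c_0\ne0$.

If $J\ge1$, then $\chi=\chi_{J-1}$ solves $4\sigma\chi''+12\chi'+W\chi=-4Jc_0B''$. Multiply by
$\sigma^2B'$ and integrate over $(-\infty,0)$. The left side gives $0$, because $B'$ solves
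\eqref{modeeq} with $z=1$. The right side gives $4Jc_0\int_{-\infty}^0\sigma(B')^2\dd\sigma\ne0$.
Hence $J=0$.
\end{proof}

\begin{prop}\label{linear}
There is $\gamma\in(0,1/5]$ such that every $\psi_0\in X_1$ can be written as
$\psi_0=(c_0+\vec c\cdot y)B'+\psi_s$, with
\[
|c_0|+|\vec c\,|\lesssim\|\psi_0\|_{X_1},\qquad
\|S(\tau)\psi_s\|_{X_1}\lesssim e^{-2\gamma\tau}\|\psi_0\|_{X_1}\quad(\tau\ge0).
\]
\end{prop}

\begin{proof}
We complexify $X_1$, and take real parts at the end. By \eqref{en},
\[
\|S(1)\psi\|_{X_1}^2\le e^{-1}\|\psi\|_{X_1}^2+C\int_0^1[S(\tau)\psi]^2\dd\tau .
\]
The integral tends to $0$ along weakly null sequences, by Lemma \ref{sob} v) and dominated
convergence. Let $\Pi_n$ be finite rank orthogonal projections increasing to the identity. It
follows that $\limsup\|S(1)(1-\Pi_n)\|\le e^{-1/2}$. So $S(1)$ is the sum of an operator of finite
rank and an operator of norm less than $3/4$. By the analytic Fredholm theorem, its spectrum
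outside the disc of radius $3/4$ consists of isolated eigenvalues of finite algebraic multiplicity.

Let $X_1=X^u\oplus X^s$, where $X^u$ is the finite-dimensional spectral subspace of the
eigenvalues of modulus at least $1$. Both subspaces are invariant under $S(\tau)$, and $S(\tau)$
decays exponentially on $X^s$. It remains to show that
$X^u\subset\mathrm{span}\{B',y_1B',y_2B'\}$.

On $X^u$ the semigroup is a matrix exponential. So $X^u$ is spanned by the initial values of modes
$\psi\not\equiv0$ with coefficients in $X_1$ and exponent $z$, $\mathrm{Re}\,z\ge0$. For such a mode,
$E_I(\psi)$ is $e^{2\tau\mathrm{Re}\,z}$ times a polynomial in $\tau$. By \eqref{entan} it vanishes if
$|I|=M$ and $i_0=0$. Hence, in the coordinates $(\sigma,y)$, $\psi$ is a polynomial in $y$, say of
degree $d$. Its coefficients are fixed linear combinations of values of $\psi$ at finitely many
points $y$, locally in $\sigma$ and also on all of $\{\sigma\le0\}$. By Lemma \ref{sob} ii) they have
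the regularity and bounds required in Lemma \ref{ode}.

For $|I|=d$ and $i_0=0$, the function $e^{d\tau}Y^I\psi$ is a mode of exponent $z+d$ which depends
only on $(\tau,\sigma)$. At least one of these is non-zero, so $z+d=1$ and all are multiples of
$e^\tau B'$. If $d=0$ we are done. Otherwise $d=1$ and $z=0$. Then $\psi-(\vec c\cdot y)B'$ depends
only on $(\tau,\sigma)$ for some $\vec c$, and it vanishes by Lemma \ref{ode}.
\end{proof}

\subsection{Improved estimates by recentring}

\begin{prop}\label{ext}
For each $\omega\in\Sp$ there are $f(\omega)\in\R$ and $p(\omega)\in\omega^\perp$, with
$|f|+|p|\lesssim\eps$, such that
\[
\|\psi^{f(\omega),p(\omega)}(\tau)\|_{X_{1/2}}\lesssim\eps e^{-\gamma\tau},\qquad\tau\ge0 .
\]
\end{prop}

\begin{proof}
Let $T\ge2$ be chosen below, and put $\tau_n=nT$. In this proof $C_T$ may depend on $T$, and $C$ may
not. Starting from $(a_0,b_0)=(0,0)$, we construct $(a_n,b_n)$ and estimate
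$\delta_n:=\|\psi^{a_n,b_n}(\tau_n)\|_{X_1}$. We know that $\delta_0\lesssim\eps$.

${\bf Step\ 1.}$ Comparison with the linear flow. On $[\tau_n,\tau_{n+1}]$ let
$\ell(\tau)=\max\{1,2+\tau-\tau_{n+1}\}$ and $\psi=\psi^{a_n,b_n}$. Let $\psi_L$ be the linear solution
with $\psi_L(\tau_n)=\psi(\tau_n)$. Suppose that $\delta_n$ and $\eps$ are small in terms of $T$. We
apply \eqref{en} first to $\psi$ and then to $\psi-\psi_L$. With Lemma \ref{sob} iii),
\eqref{force} and a continuity argument, this gives
\begin{equation}\label{step}
\|\psi\|_{X_{\ell(\tau)}}\le C_T(\delta_n+\eps e^{-\tau_n}),\qquad
\|\psi-\psi_L\|_{X_{\ell(\tau)}}\le C_T(\delta_n^2+\eps e^{-\tau_n}).
\end{equation}
Decompose $\psi(\tau_n)$ by Proposition \ref{linear}. The part $\psi_s$ decays in $X_1$ up to time
$\tau_{n+1}-1$. In the last unit of time the flow is bounded from $X_1$ to $X_2$. Therefore
\begin{equation}\label{dec}
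\psi(\tau_{n+1})=(-\alpha+2\beta\cdot y)B'+R_n,
\end{equation}
where
\[
|\alpha|+|\beta|\le C_T\delta_n,\qquad
\|R_n\|_{X_2}\le Ce^{-2\gamma T}\delta_n+C_T(\delta_n^2+\eps e^{-\tau_n}).
\]

${\bf Step\ 2.}$ Recentring. Put $a_{n+1}=a_n+e^{-\tau_{n+1}}\alpha$ and $b_{n+1}=b_n+\beta$. By
\eqref{frame}, at time $\tau_{n+1}$,
\begin{equation}\label{change}
\psi^{a_{n+1},b_{n+1}}(w,y)=\psi(w+\alpha,y+\beta)+B(w+\alpha-|y+\beta|^2)-B(w-|y|^2).
\end{equation}
The last two terms equal $(\alpha-2\beta\cdot y)B'+O(|\alpha|^2+|\beta|^2)$ in $X_1$, by Lemma
\ref{bubble} i). They cancel the translate of the first term of \eqref{dec}, up to an error of the
same size. By Lemma \ref{sob} iv),
\[
\delta_{n+1}\le Ce^{-2\gamma T}\delta_n+C_T(\delta_n^2+\eps e^{-\tau_n}).
\]

${\bf Step\ 3.}$ Convergence. Fix $T$ so that $Ce^{-\gamma T}\le1/4$. Then choose $K$ large and
$\eps_0$ small. By induction, $\delta_n\le K\eps e^{-\gamma\tau_n}$ and $|a_n|+|b_n|\lesssim\eps$ for
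all $n$. Moreover $(a_n,b_n)$ converges to a limit $(f,p)$, with
\[
e^{\tau_n}|a_n-f|+|b_n-p|\lesssim\eps e^{-\gamma\tau_n}.
\]
For $\tau\in[\tau_n,\tau_{n+1}]$, use the identity \eqref{change} with $\alpha=e^\tau(f-a_n)$ and
$\beta=p-b_n$. The conclusion follows from \eqref{step} and Lemma \ref{sob} iv).
\end{proof}

\subsection{Pointwise estimates and the shape of the wall}

\begin{lem}\label{point}
Let $\psi=\psi^{f(\omega),p(\omega)}$. For $\tau\ge0$, $w\le1/2$, $|y|\le1$ and $k\le16$, we have
$|\p^k_{\tau,w,y}\psi|\lesssim\eps e^{-\gamma\tau}$.
\end{lem}

\begin{proof}
Integrating \eqref{psieq} in $w$ gives
\[
\p_\tau\psi=-w\p_w\psi+\frac14\int_{-\infty}^w
\big(\Delta_y\psi-V'(B+\psi)+V'(B)+F^{f,p}\big)\dd w' .
\]
We claim that $|\p_\tau^j\p^k_{w,y}\psi|\lesssim\eps e^{-\gamma\tau}\kappa^{j-19}$ for $2j+k\le32$. For
$j=0$ this follows from Proposition \ref{ext} and Lemma \ref{sob} ii). By the formula above and
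\eqref{force}, each further $\p_\tau$ costs two derivatives in $(w,y)$ and one power of $\kappa$.
Since $j\le16$, all the integrals converge.
\end{proof}

With $u,v,y$ the coordinates attached to $\omega$, put
\begin{align*}
\sigma_\omega(t,x):={}&(u-f(\omega))v-|y-p(\omega)|^2\\
={}&t^2-|x|^2-f(\omega)(t+\omega\cdot x)+2x\cdot p(\omega)-|p(\omega)|^2 .
\end{align*}
Lemma \ref{point} shows that
\begin{equation}\label{wall}
|\phi-B(\sigma_\omega)|\lesssim\eps v^{-\gamma}\qquad
\text{if } t\ge0,\ v\ge1,\ |y-p(\omega)|\le\tfrac12,\ \sigma_\omega\le\tfrac14 .
\end{equation}
To compare two directions, let $\theta=|\omega-\omega'|$ and
\[
\mathcal R(\omega,\omega'):=f(\omega)-f(\omega')+(\omega-\omega')\cdot p(\omega').
\]
At a point $(t,r\omega)$ we have $t+\omega'\cdot x=t+r-r\theta^2/2$. Since
$\omega'\cdot p(\omega')=0$, at this point
\begin{equation}\label{two}
\sigma_{\omega'}-\sigma_\omega=(t+r)\mathcal R(\omega,\omega')+|p(\omega)|^2-|p(\omega')|^2
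+O\big(\eps|t-r|\theta+\eps r\theta^2\big).
\end{equation}

\begin{lem}\label{reg}
We have $|\mathcal R(\omega,\omega')|\lesssim\eps\theta^{1+\gamma}$ and
$|p(\omega)-p(\omega')|\lesssim\eps\theta^\gamma$. Consequently $p=-\nabla f$ and
$\|f\|_{C^{1,\gamma}(\Sp)}\lesssim\eps$.
\end{lem}

\begin{proof}
We may assume $0<\theta\le1/100$. Let $v$ be either $(10\theta)^{-1}$ or $(5\theta)^{-1}$, and consider
the points $(t,r\omega)$ with $t+r=v$. There both $\sigma_\omega$ and $\sigma_{\omega'}$ equal
$(t-r)v+O(\eps v)$. So at some such point $\max\{\sigma_\omega,\sigma_{\omega'}\}=0$ and
$|t-r|\lesssim\eps$. As $r\theta\le1/5$, the estimate \eqref{wall} applies at this point for both
directions. Hence $|B(\sigma_\omega)-B(\sigma_{\omega'})|\lesssim\eps\theta^\gamma$. One of the two
arguments is $0$, so Lemma \ref{bubble} ii) gives
$|\sigma_\omega-\sigma_{\omega'}|\lesssim\eps\theta^\gamma$. By \eqref{two},
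\[
v\,\mathcal R(\omega,\omega')+|p(\omega)|^2-|p(\omega')|^2=O(\eps\theta^\gamma).
\]
Subtracting these relations for the two values of $v$ proves the first bound. Next,
\[
(\omega''-\omega)\cdot(p(\omega)-p(\omega'))
=\mathcal R(\omega'',\omega)-\mathcal R(\omega'',\omega')+\mathcal R(\omega,\omega').
\]
Let $\omega''$ range over the circle $|\omega''-\omega|=\theta$. Since
$|\omega\cdot(p(\omega)-p(\omega'))|\lesssim\eps\theta$, the second bound follows.
\end{proof}

In particular $\sigma_f=\sigma_\omega$ at $(t,r\omega)$. Using \eqref{wall}, and \eqref{cauchy} when
$t+r\le1$, we conclude that
\begin{equation}\label{extmain}
\text{\eqref{main} holds wherever } t\ge0 \text{ and } \sigma_f\le\sigma_* .
\end{equation}

\section{Stability in the interior region}\label{s4}

\subsection{The foliation}

Let $s_1:=(\sigma_*/2)^{1/2}$. We regard $\Hy$ as the set of future unit timelike vectors $\nu$,
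with covariant derivative $\nabla$ and distance $d$. For a tensor $Z$ on $\Hy$ we write
$|Z|_k=\sum_{j\le k}|\nabla^jZ|$. Put $\delta(\nu):=\eps(\nu^0)^{-\gamma}$. Since $\nu^0$ is the
hyperbolic cosine of the distance to $e_0=(1,0,0,0)$,
\begin{equation}\label{slow}
\delta(\nu)\le\delta(\nu')e^{\gamma d(\nu,\nu')}.
\end{equation}

\begin{lem}\label{fol}
There is a smooth spacelike graph $\Sigma=\{t=t_\Sigma(x)\}$ over $\R^3$, on which
$\phi=\Theta(s_1)$, with the following properties.
\begin{itemize}
\item[i)] $\sigma_f\le\sigma_*$ for $0\le t\le t_\Sigma(x)$.
\item[ii)] The future unit normal $\nu:\Sigma\to\Hy$ is a diffeomorphism. Its inverse $Q$ satisfies
${\rm d}Q=(s_1+A)\,{\rm d}\nu$ with $A$ symmetric, and
\[
|A|_{14}+|(\nu^\alpha\p_\alpha\phi)\circ Q-\Theta'(s_1)|_{14}\lesssim\delta(\nu).
\]
\item[iii)] Every point of $\{t\ge t_\Sigma(x)\}$ has the form $P(s,\nu):=Q(\nu)+(s-s_1)\nu$ with
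$s\ge s_1$. At $P(s,\nu)$,
\[
t+r\sim s\nu^0,\qquad \sigma_f=s^2\big(1+O(\delta(\nu))\big).
\]
\end{itemize}
\end{lem}

\begin{proof}
${\bf Step\ 1.}$ Construction of $\Sigma$. Fix $x=r\omega$. By \eqref{extmain},
$\phi(0,x)<B(s_1^2)$, while $\phi>B(s_1^2)$ at the first time when $\sigma_f=\sigma_*$. Let
$t_\Sigma(x)$ be the first positive time at which $\phi=B(s_1^2)$. Then i) holds. At the point
$Q=(t_\Sigma(x),x)$, put $v_Q=t+r$ and $\delta_Q=\eps v_Q^{-\gamma}$. By \eqref{extmain} we have
$\sigma_f(Q)=s_1^2+O(\delta_Q)$. Hence $v_Q\ge s_1/2$ and $t_\Sigma(x)\ge|x|-1$.

Let $(\hat t,\hat x)$ be the inertial frame whose null coordinates are
\[
\hat u=\frac{v_Q}{s_1}(u-f(\omega)),\qquad\hat v=\frac{s_1}{v_Q}v,\qquad\hat y=y-p(\omega).
\]
In this frame $\sigma_\omega=\hat t^2-|\hat x|^2$ and $\hat Q=s_1e_0+O(\eps)$. Consider the Euclidean
ball of radius $s_1/8$ about $s_1e_0$. On it $\frac34s_1^2\le\sigma_\omega\le\sigma_*$, and
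\begin{equation}\label{close}
\|\phi-B(\hat t^2-|\hat x|^2)\|_{C^{16}}\lesssim\delta_Q .
\end{equation}
This follows from Lemma \ref{point} if $v_Q\ge2$, and from \eqref{cauchy} otherwise. In particular
the gradient of $\phi$ is timelike at $Q$, so the first crossing is transversal. Thus $t_\Sigma$ is
smooth and $\Sigma$ is spacelike.

By \eqref{close}, the level set of $\phi$ contains a connected piece through $Q$, of fixed size,
which is $O(\delta_Q)$-close in $C^{16}$ to the hyperboloid $\hat t^2-|\hat x|^2=s_1^2$. The graph
$\Sigma$ meets this piece in an open and closed subset, so it contains the piece. The normal at $Q$ is
\begin{equation}\label{normal}
\hat\nu=\hat Q/s_1+O(\delta_Q).
\end{equation}
Hence $\nu^0\sim v_Q$ and $\delta_Q\sim\delta(\nu)$. On each piece, $\nu$ is a diffeomorphism onto a
set containing a ball of fixed radius about $\nu(Q)$. The pull-back of the metric of $\Hy$ is
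therefore complete, and $\nu$ is a covering map. As $\Hy$ is simply connected, $\nu$ is a
diffeomorphism. The bounds in ii) follow from \eqref{close}, since both quantities vanish for the
exact bubble.

${\bf Step\ 2.}$ Proof of iii). Let $P$ lie above $\Sigma$. The causal past of $P$ meets $\Sigma$ in a
compact set, because $t_\Sigma\ge|x|-1$. At a point $Q$ of this set with the largest Lorentzian
distance to $P$, the vector $P-Q$ is timelike and normal to $\Sigma$. So $P=P(s,\nu)$ for some
$(s,\nu)$.

Now let $P=P(s,\nu)$, let $\omega$ be the direction of $Q(\nu)$, and write $\delta=\delta(\nu)$. By
\eqref{normal},
\[
\hat P=\frac s{s_1}\hat Q+O(\delta s)=s\,(e_0+O(\eps)).
\]
It follows that $\sigma_\omega(P)=s^2(1+O(\delta))$. It also follows that at $P$ we have
$v\sim s\nu^0$, $|u|\lesssim1+s/\nu^0$ and $|y|\lesssim\eps s$. Hence $t+r\sim s\nu^0$.

Let $\omega_P$ be the direction of $P$. If $\nu^0$ exceeds a large fixed constant, then
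$\theta=|\omega_P-\omega|\lesssim\eps/\nu^0$ and $|t-r|\lesssim s$. By \eqref{two} and Lemma \ref{reg},
\[
|\sigma_f(P)-\sigma_\omega(P)|\lesssim s\nu^0\eps\theta^{1+\gamma}+\eps\theta^\gamma
+\eps s\theta+\eps s\nu^0\theta^2\lesssim\delta s .
\]
If $\nu^0$ is below that constant, then $\delta\sim\eps$. Both functions equal $t^2-r^2+O(\eps s)$ at
$P$, and the same bound holds. This proves iii).
\end{proof}

\subsection{Bootstrap setting}

The map $P$ is a local diffeomorphism on $[s_1,\infty)\times\Hy$. It pulls the Minkowski metric back
to $-{\rm d}s^2+|(s+A)\,{\rm d}\nu|^2$. Consequently
\[
-\Box=\p_s^2+\Big(\frac3s+\tilde H\Big)\p_s-s^{-2}\mathcal L,\qquad
\mathcal L=\nabla_i(h^{ij}\nabla_j\,\cdot\,)+h^i\nabla_i .
\]
Here $\tilde H=\mathrm{tr}(s+A)^{-1}-3/s$, and $\mathcal L$ is the Laplacian of the metric
$|(1+A/s)\,{\rm d}\nu|^2$. With $g^{ij}$ the inverse metric of $\Hy$, Lemma \ref{fol} ii) gives
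\begin{equation}\label{coef}
s|h^{ij}-g^{ij}|_{13}+s|h^i|_{12}+s^2|\p_sh^{ij}|+s^2|\tilde H|_{12}\lesssim\delta .
\end{equation}
Let $Z:=s^{3/2}(\phi\circ P-\Theta(s))$. Since $\Theta''+3\Theta'/s+V'(\Theta)=0$, we obtain
\begin{equation}\label{Zeq}
Z_{ss}+\mu^2Z-s^{-2}\mathcal LZ=G,
\end{equation}
where
\[
G=\frac{3Z}{4s^2}-\tilde H\Big(Z_s-\frac{3Z}{2s}+s^{3/2}\Theta'\Big)
-s^{3/2}\big(V'(\Theta+s^{-3/2}Z)-V'(\Theta)\big)+\mu^2Z .
\]
At $s=s_1$ we have $Z=0$ and $|Z_s|_{14}\lesssim\delta$.

The quantity $\sup_\nu|Z|_6$ is finite and continuous in $s$. Indeed, on a bounded interval of $s$
the solution near $\nu$ depends only on the data in a ball of bounded radius about $\nu$. These data
are uniformly bounded in $H^{13}\times H^{12}$, and $V$ has bounded derivatives, so the usual local
energy estimates apply uniformly in $\nu$. We make the bootstrap assumption
\begin{equation}\label{boot}
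|Z|_6\le1\qquad\text{on }[s_1,S]\times\Hy .
\end{equation}

\begin{prop}\label{int}
If \eqref{boot} holds, then $|Z|_6\lesssim\delta(\nu)$ on $[s_1,S]\times\Hy$, with a constant
independent of $S$.
\end{prop}

For small $\eps$ this improves \eqref{boot}. The conclusion then holds for all $s\ge s_1$.

\subsection{Improved estimates in the interior region}

\begin{proof}[Proof of Proposition \ref{int}]
By Lemma \ref{bubble} iii), $V''(\Theta)-\mu^2=O(s^{-3/2})$. The terms of $G$ which are at least
quadratic in $Z$ also carry a factor $s^{-3/2}$. So \eqref{coef} and \eqref{boot} give
\begin{equation}\label{G}
|G|_k\lesssim s^{-3/2}\big(|Z|_k+|Z_s|_k+\delta\big),\qquad k\le12 .
\end{equation}

${\bf Step\ 1.}$ A local energy bound with growth. Let $Z_k=\nabla^kZ$ and
\[
e=\sum_{k\le12}\big(|\p_sZ_k|^2+\mu^2|Z_k|^2+s^{-2}h^{ij}\nabla_iZ_k\cdot\nabla_jZ_k\big).
\]
By \eqref{coef}, and since $\Hy$ has constant curvature,
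\[
s^{-2}\big|\nabla^k\mathcal LZ-\nabla_i(h^{ij}\nabla_jZ_k)\big|
\lesssim s^{-2}\big(|Z|_k+s^{-1}|Z|_{k+1}\big)\lesssim s^{-2}e^{1/2}.
\]
Apply $\nabla^k$ to \eqref{Zeq} and multiply by $2\p_sZ_k$. This gives
\[
\p_se\le\nabla_iJ^i+Cs^{-3/2}(e+\delta^2),\qquad
J^i=2s^{-2}\sum_{k\le12}h^{ij}\nabla_jZ_k\cdot\p_sZ_k .
\]
For small $\eps$ we have $|J|\le\frac5{4s}e$. Fix $\nu_0$ and $s_0\in[s_1,S]$, and integrate over the
shrinking balls
\[
d(\nu,\nu_0)\le1+\tfrac54\log(s_0/s),\qquad s_1\le s\le s_0 .
\]
The boundary term has a good sign. These balls have volume $O(s_0^{5/2})$. By \eqref{slow} and
$\gamma\le1/5$, we have $\delta^2\lesssim\delta(\nu_0)^2s_0^{1/2}$ on them. By Gronwall's inequality,
the integral of $e(s_0,\cdot)$ over the unit ball about $\nu_0$ is $O(\delta(\nu_0)^2s_0^3)$.
Sobolev's inequality yields
\begin{equation}\label{crude}
|Z|_{10}+|Z_s|_{10}\lesssim\delta s^{3/2}.
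\end{equation}

${\bf Step\ 2.}$ Removing the growth. For fixed $\nu$, regard the derivatives of \eqref{Zeq} as
forced oscillators in $s$, with $s^{-2}\mathcal LZ$ as part of the force. By \eqref{G} and Gronwall's
inequality, for $k\le8$,
\[
(|Z|_k+|Z_s|_k)(s,\nu)\lesssim\delta(\nu)+\int_{s_1}^s(s')^{-2}|Z|_{k+2}(s',\nu)\dd s' .
\]
With \eqref{crude} this gives first $|Z|_8\lesssim\delta s^{1/2}$, and then $|Z|_6\lesssim\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The bound on $f$ is Lemma \ref{reg}. Below $\Sigma$, the estimate \eqref{main} follows from
\eqref{extmain} and Lemma \ref{fol} i). Every other point is of the form $P(s,\nu)$. There
Proposition \ref{int} gives $|\phi-\Theta(s)|\lesssim\delta s^{-3/2}$. By Lemma \ref{fol} iii) and Lemma
\ref{bubble} iii), $|\Theta(s)-B(\sigma_f)|\lesssim\delta s^{-1/2}$. Hence
\[
|\phi-B(\sigma_f)|\lesssim\eps(\nu^0)^{-\gamma}s^{-1/2}\lesssim\eps(s\nu^0)^{-\gamma}
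\lesssim\eps(1+t+r)^{-\gamma}.
\]
Points with $\sigma_f\ge1$ lie above $\Sigma$, and there
$|\phi-\phi_+|\lesssim s^{-3/2}\sim\sigma_f^{-3/4}$. Finally, \eqref{main} shows that $\phi$ stays
within $O(\eps)$ of $[0,\phi^*]$. So $\phi$ solves \eqref{eq} with the original potential.
\end{proof}

\section{Non-spherical limits}\label{s5}

\begin{proof}[Proof of Theorem \ref{thm2}]
Fix $\phi_0,\phi_1\in C_c^\infty(\R^3)$. In this proof constants may depend on them. As $\eps\to0$,
the function $\eps^{-1}(\phi-\phi_b)$ converges locally uniformly to the solution $\psi$ of
$-\Box\psi+V''(\phi_b)\psi=0$ with data $(\phi_0,\phi_1)$. The functions $f_\eps/\eps$ are bounded in
$C^{1,\gamma}$. Let $f_*$ be any of their uniform limit points. Divide \eqref{main} by $\eps$ and pass to
the limit at a fixed point. We find
\[
|\psi+f_*(\omega)(t+r)B'(t^2-r^2)|\lesssim1 .
\]
Outside the cone put $t=\rho\sinh\vartheta$ and $r=\rho\cosh\vartheta$, with $\vartheta\ge0$. Since
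$B'(-\rho^2)=-\Phi'(\rho)/(2\rho)$, the last estimate reads
$\psi=\frac12f_*e^\vartheta\Phi'+O(1)$. So the function
\[
\xi(\vartheta,\omega):=\frac{\int_0^\infty\psi\,\Phi'\rho\dd\rho}{\int_0^\infty(\Phi')^2\rho\dd\rho}
\]
satisfies $2e^{-\vartheta}\xi\to f_*$ as $\vartheta\to\infty$. In particular $f_*$ is unique, and
$f_\eps/\eps\to f_*$.

In these coordinates
\[
-\Box=-\p_\rho^2-\frac3\rho\p_\rho
+\rho^{-2}\big(\p_\vartheta^2+2\tanh\vartheta\,\p_\vartheta-\cosh^{-2}\!\vartheta\,\Delta_{\Sp}\big).
\]
Multiply the equation for $\psi$ by $\Phi'\rho^3$ and integrate in $\rho$. For bounded $\vartheta$ the
support of $\psi$ is bounded in $\rho$. As $\Phi'$ solves \eqref{eta} with $z=1$, we get
\[
\xi_{\vartheta\vartheta}+2\tanh\vartheta\,\xi_\vartheta-\cosh^{-2}\!\vartheta\,\Delta_{\Sp}\xi-3\xi=0 .
\]
Let $g$ be a spherical harmonic. For $\xi=\xi_0(\vartheta)g(\omega)$ this is an ordinary differential
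equation whose coefficients converge exponentially to those of $\xi_0''+2\xi_0'-3\xi_0=0$. It
therefore has a solution with $2e^{-\vartheta}\xi_0\to1$. At $\vartheta=0$ we have $\psi=\phi_0$ and
$\p_\vartheta\psi=r\phi_1$. We can thus produce the Cauchy data of $\xi_0g$ by taking $\phi_0$ and
$\phi_1$ to be $g(\omega)$ times suitable functions in $C_c^\infty((0,\infty))$ of $r$. Then $f_*=g$.
The case of a finite sum follows by linearity.

Suppose that $g$ has a component of degree at least $2$. For small $\eps$, the function $f_\eps$ is then
not of the form $c^0-\vec c\cdot\omega$. Given $c=(c^0,\vec c\,)$, choose $\omega$ with
$f_\eps(\omega)\ne c^0-\vec c\cdot\omega$. For large $t$ consider the point $(t,r\omega)$ at which
$\sigma_{f_\eps}=0$. There $\phi\to\Phi(0)$ by \eqref{main}, while
\[
(t-c^0)^2-|r\omega-\vec c\,|^2=2t\big(f_\eps(\omega)-c^0+\vec c\cdot\omega\big)+O(1)\to\pm\infty .
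\]
So the translated bubble tends to $\phi_+$ or to $0$ at these points. This proves the theorem.
\end{proof}

\appendix
\section{The bubble and the quartic potentials}\label{sA}

\begin{proof}[Proof of Lemma \ref{bubble}]
Near $\sigma=0$ the equation for $B$ is equivalent to
\[
B'(\sigma)=-\frac14\int_0^1\xi\,V'(B(\xi\sigma))\dd\xi,\qquad B(0)=\Phi(0).
\]
This has a unique continuous solution, which is smooth and equals $\Phi(\sqrt{-\sigma})$ for
$\sigma\le0$. Statement i) is the standard exponential decay of $\Phi$ and its derivatives, which
follows from $V''(0)>0$. Statement ii) follows from $\Phi'<0$ and $B'(0)=-V'(\Phi(0))/8>0$.

For iii), let $E=\frac12(\Theta')^2+V(\Theta)-V(\phi_+)$. Then $E'=-3(\Theta')^2/s$. By (H3), $\Theta$
exists for all $s$ and stays in $[\Phi(0),\phi^*]$. On this interval
\[
(\Theta-\phi_+)V'(\Theta)\sim V(\Theta)-V(\phi_+)\sim(\Theta-\phi_+)^2 .
\]
For large $s$, the quantity $\tilde E=E+\frac3{2s}(\Theta-\phi_+)\Theta'$ equals $E(1+O(1/s))$, and
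\[
\tilde E'=-\frac3{2s}\big((\Theta')^2+(\Theta-\phi_+)V'(\Theta)\big)+O(s^{-2}E).
\]
This gives first $E\lesssim s^{-c_1}$ for some $c_1\in(0,1)$. The bracket equals $2E+O(E^{3/2})$, so
$\tilde E'=-3s^{-1}\tilde E\,(1+O(s^{-c_1/2}))$. Hence $E\lesssim s^{-3}$.
\end{proof}

We now check (H1)--(H3) for \eqref{quartic}. After rescaling $\Phi$ and the variable in $\R^4$, the
bounce equation is $\Delta\Phi-\Phi^3+\Phi^2-\mu_0\Phi=0$ with $\mu_0>0$. We use two published results.
\begin{itemize}
\item Lewin and Rota Nodari \cite{LR} consider $\Delta u-u^p+u^q-\mu_0u=0$ in $\R^n$, with $n\ge2$,
$p>q>1$ and $\mu_0>0$ such that the potential takes negative values on $(0,\infty)$. They prove that
there is a unique positive solution tending to zero, up to translations. It is radial and
decreasing, and the kernel of the linearized operator is spanned by its partial derivatives.
\item By Berestycki and Lions \cite{BL} (see also \cite{CGM}), a positive solution is obtained, after a
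dilation, by minimizing $\int|\nabla u|^2$ with the integral of the potential fixed at a negative value.
\end{itemize}
The first result gives (H1), and shows that there is no radial kernel. By uniqueness, $\Phi$ is the
solution in the second result. So the form $\cQ$ is non-negative on the subspace
$\{\int_{\R^4}V'(\Phi)\eta=0\}$ of codimension one, and there is at most one negative eigenvalue. This
proves (H2). Finally, $V'(\Phi(0))=\Delta\Phi(0)\le0$, with strict inequality since $\Phi$ is not
constant. So $\Phi(0)$ lies strictly between the two positive zeros of $V'$, and (H3) follows.

\end{document}
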